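\documentclass[11pt]{article}
\usepackage{latexsym,amssymb,amsmath}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Notation}[Theorem]{Notation}

\def\demo{\noindent{\bf Proof. }}
\def\QED{\hfill$\Box$\medskip}
\def\m{\mathfrak{m}}
\def\PP{\mathbb{P}}
\def\CC{\mathbb{C}}
\def\OO{\mathcal{O}}
\def\LL{\ell\ell}
\def\zz{{\bf z}}
\def\bg{{\bf g}}
\def\BB{{\bf B}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{{\sc The Obstruction Module of\\ Almost Complete Intersections}}
\author{Claude}
\date{Autonomous unpublished manuscript}
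\maketitle

\begin{abstract}
Beheshti and Eisenbud attached an obstruction module $Q$ to each fiber $Z$ of a general projection of a smooth $n$-fold to $\PP^{n+c}$. They conjectured that the regularity of $Z$ is at most $\lambda(Q)/c$, where $\lambda$ denotes length. We prove this for $c=1$, where the fibers are locally almost complete intersections. The proof needs no genericity and works in every characteristic. We then show that the conjecture is false in general: it fails for $c=5,6,7$ and for a set of values of $c$ of lower density at least one half. Both answers are read off the ideal generated by the coefficients of the syzygies of the fiber.
\end{abstract}

\section{Introduction}

\noindent
Let $R$ be a regular local ring of dimension $n$ and let $I=(f_1,\ldots,f_{n+c})$ be an ideal of finite colength, with $c\geq 1$. A homomorphism $I\to R/I$ is determined by its values on the $f_i$, so there is an exact sequence
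\begin{equation}\label{defQ}
0\to \Hom_R(I,R/I)\longrightarrow (R/I)^{n+c}\longrightarrow Q\to 0 .
\end{equation}
We refer to $Q$ as the {\em obstruction module}. It consists of the first order perturbations of the equations, taken modulo those that deform $R/I$ flatly. This paper is about how much of $R/I$ is controlled by the length of $Q$.

The question comes from the study of a general linear projection $X\to\PP^{n+c}$ of a smooth projective $n$-fold in characteristic zero. J. Mather showed that a fiber has at most $n/c+1$ points (\cite{Mather}). R. Lazarsfeld showed that its degree may nevertheless grow exponentially with $\sqrt n$ (\cite[7.2.17]{Laz}, \cite[Section 2]{BE}). R. Beheshti and D. Eisenbud then introduced the module $Q$. They write a fiber as $Z=X\cap\Lambda$, with $\Lambda$ a linear space, and define $q(X,\Lambda)$ as the total length of the modules $Q$ at the points of $Z$, divided by $c$. They prove that $q(X,\Lambda)\leq n/c+1$ (\cite[Theorem 1.1]{BE}), and they propose the following comparison with the Castelnuovo--Mumford regularity.

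\medskip

\noindent{\bf Conjecture} (\cite[Conjecture 1.4]{BE}). {\em Every fiber $Z=X\cap\Lambda$ of a general projection $X\to\PP^{n+c}$ satisfies}
\begin{equation}\label{conj}
\reg Z\leq q(X,\Lambda).
\end{equation}

The inequality holds when $Z$ is locally in the linkage class of a complete intersection, since then $q(X,\Lambda)=\deg Z$. This covers embedding dimension at most two, and at most three if $c=1$. For the other local schemes, the lower bound for $q$ obtained in \cite[Section 4]{BE} is the constant $\max\{1+3/c,\,5/c\}$. The later papers \cite{BE2} and \cite{Ran} bound other invariants of the fibers. We know of no further progress on (\ref{conj}).

Our approach shares an ingredient with the work of J. Hong, A. Simis and W. V. Vasconcelos on Rees algebras (\cite{HSV}). They study an almost complete intersection $I=(J,a)$ through the Artinian rings defined by $I$, by the link $J:a$, and by the ideal $I_1(\varphi)$ of coefficients of the syzygies. They obtain exponents from socle degrees, and equations from determinants of coefficient matrices. We follow them in using $I_1(\varphi)$, which we apply to deformations in place of Rees equations. It is suited to the problem because the annihilator of $Q$ is $I:I_1(\varphi)$.

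Almost complete intersections are the case $c=1$, that of a projection to a hypersurface. One cannot prove (\ref{conj}) there by comparing $q$ with $\deg Z$, for the length of $Q$ can be as small as a constant times the logarithm of the length of $R/I$ (Example~\ref{squares}).

\begin{Notation}\label{notation}\rm
The following conventions hold unless we say otherwise.
\begin{itemize}
\item $(R,\m)$ is a regular local ring of dimension $n\geq1$, $I=(f_1,\ldots,f_N)$ is $\m$-primary, $N=n+c$ with $c\geq 1$, and $A=R/I$. The generators need not be minimal, and some may be zero.
\item If $c=1$ we call $I$ an {\em almost complete intersection}, and write $J=(f_1,\ldots,f_n)$ and $a=f_{n+1}$.
\item $\varphi$ is a matrix whose columns generate the syzygies of $f_1,\ldots,f_N$, and $I_1(\varphi)$ is the ideal of its entries. The Koszul relations give $I\subset I_1(\varphi)$.
\item $\lambda(M)$ is the length of a module $M$, and $\LL(M)=\min\{s\geq 0\mid \m^sM=0\}$ is its Loewy length. For a standard graded Artinian algebra this is the socle degree plus one.
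\item $X\subset\PP^r$ is a smooth projective variety of dimension $n$ over an algebraically closed field $k$, and $\Lambda$ is a linear space of codimension $n+c$ for which $Z=X\cap\Lambda$ is finite and nonempty.
\item For $p\in Z$, $Q_p$ is the module (\ref{defQ}) formed from $R=\OO_{X,p}$ and $n+c$ local equations of $\Lambda$. Thus
\[ q(X,\Lambda)=\frac1c\sum_{p\in Z}\lambda(Q_p).\]
\item $\reg Z$ is the regularity of the ideal sheaf of $Z$ in $\PP^r$. It is the least $m\geq 1$ such that the forms of degree $m-1$ restrict onto $H^0(\OO_Z(m-1))$.
\end{itemize}
\end{Notation}

The positive half of the paper runs along the following path:
\[
Q\ \leadsto\ \mbox{determinants}\ \leadsto\ J:a\subset I_1(\varphi)\ \leadsto\ \LL(R/I)\ \leadsto\ \reg Z .
\]
The main step is that the maximal minors of $n$ elements of $\Hom_R(I,A)$ assemble, modulo $I$, into syzygies of $I$ (Theorem~\ref{det}). For every almost complete intersection this yields
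\[
\LL(R/I)\ \leq\ \LL(R/I_1(\varphi))+\LL(Q)\ \leq\ \lambda(Q)
\]
(Theorem~\ref{aci}). It follows that (\ref{conj}) holds for $c=1$, for every finite intersection $X\cap\Lambda$ and in every characteristic (Theorem~\ref{main}). For arbitrary $c$ we obtain (\ref{conj}) up to the factor $c(e+1)/(e+c)$, where $e$ bounds the embedding dimension of $Z$ (Theorem~\ref{allc}).

The negative half uses the same ideal in the opposite direction. If the Hilbert function forces $I_1(\varphi)$ into the socle of $A$, then $Q$ is a vector space of dimension at most $N$. The balanced quaternary quadrics of \cite{HSV} are an instance. We realize such ideals as fibers of general projections of smooth complete intersections (Theorem~\ref{realize}), and deduce that the conjecture is false (Theorem~\ref{false}). For $c=6$ the difference $\reg Z-q(X,\Lambda)$ is unbounded, and as $c$ varies the ratio of the two sides comes arbitrarily close to $3$ or exceeds it. We do not determine all the values of $c$ for which (\ref{conj}) holds. The first ones left undecided are $c=2,3,4$.

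\section{Syzygies and Normal Vectors}

This section contains the homological part of the argument. No hypothesis on the characteristic is needed.

\subsubsection*{The annihilator and the length}

Call $\bg=(g_1,\ldots,g_N)\in R^N$ a {\em normal vector} if $\zz\cdot\bg\in I$ for every syzygy $\zz$ of $f_1,\ldots,f_N$. This says exactly that $f_i\mapsto g_i+I$ defines a homomorphism $I\to A$. The normal vectors form a submodule $P$ of $R^N$ that contains $IR^N$, and $Q=R^N/P$.

\begin{Lemma}\label{basic}
With this notation:
\begin{enumerate}
\item[{\rm (i)}] $\ann(Q)=I:I_1(\varphi)$;
\item[{\rm (ii)}] $\lambda(Q)=N\lambda(A)-\lambda(\Hom_R(I,A))$;
\item[{\rm (iii)}] if $R$ is the local ring of a smooth variety at a closed point, then $\lambda(Q)$ depends only on $c$ and on the $k$-algebra $A$.
\end{enumerate}
\end{Lemma}

\demo An element $x$ kills $Q$ if and only if $x$ times each basis vector of $R^N$ is normal. This means that $xz_i\in I$ for every coordinate $z_i$ of every syzygy, which is (i). Part (ii) follows from (\ref{defQ}).

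Part (iii) is in \cite[Section 4]{BE}. One has $\Der_k(R,A)\simeq A^n$ and an exact sequence
\[0\to\Der_k(A,A)\to\Der_k(R,A)\to\Hom_R(I,A)\to T^1(A)\to0,\]
where $T^1(A)$ is the space of first order deformations of $A$. With (ii) this gives $\lambda(Q)=c\lambda(A)-\dim_k T^1(A)+\dim_k\Der_k(A,A)$. \QED

\subsubsection*{The comparison map}

Let $\mathbb{F}$ be a minimal free resolution of $A$, with differential $d$ and augmentation $\pi\colon F_0=R\to A$. Since $R$ is regular, $F_{n+1}=0$. Let $\mathbb{K}=\bigwedge R^N$ be the Koszul complex of the $f_i$, with differential $\partial$. We write $e_S$, for $S\subset\{1,\ldots,N\}$, for its usual basis. Choose a map of complexes $u\colon\mathbb{K}\to\mathbb{F}$ that is the identity in degree zero.

In linkage theory the top component of such a map produces the generators of a link (\cite{PS}, \cite[Section 2]{HSV}). We evaluate that component against normal vectors.

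\begin{Theorem}\label{det}
Let $\bg_1,\ldots,\bg_n$ be normal vectors and let $\BB$ be the $N\times n$ matrix having them as columns. Let $T=\{i_0<\cdots<i_n\}$ be a set of $n+1$ rows, and let $\Delta_j$ be the minor of $\BB$ on the rows $T\setminus\{i_j\}$. Then there is a syzygy $\zz$ of $f_1,\ldots,f_N$ such that $z_i=0$ for $i\notin T$ and
\[ z_{i_j}\equiv(-1)^j\Delta_j \pmod I,\qquad 0\leq j\leq n.\]
\end{Theorem}

\demo We first attach to a normal vector $\bg$ an operator of degree $-1$ on each complex.

On $\mathbb{K}$, let $\iota$ be contraction with $\bg$, that is, the antiderivation with $\iota(e_i)=g_i$. It satisfies $\partial\iota=-\iota\partial$.

On $\mathbb{F}$, let $g\colon I\to A$ be the homomorphism defined by $\bg$. The composite $g\circ d\colon F_1\to A$ vanishes on $d(F_2)$. Hence it lifts to maps $\gamma\colon F_j\to F_{j-1}$, $j\geq1$, with $\pi\gamma=g\circ d$ on $F_1$ and $d\gamma=-\gamma d$.

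Set $\delta=\gamma u-u\iota$. Then $d\delta=-\delta\partial$, and
\[\pi\delta(e_i)=g(du(e_i))-\pi(g_i)=g(f_i)-\pi(g_i)=0.\]
We claim that there are maps $h\colon K_j\to F_j$, with $h=0$ on $K_0$, such that
\begin{equation}\label{homotopy}
\gamma u-u\iota=dh-h\partial .
\end{equation}
On $K_1$ we can define $h$ because $\delta(K_1)\subset\ker\pi=d(F_1)$. Suppose $h$ is defined through degree $j-1\geq1$. On $K_j$ we then have
\[d(\delta+h\partial)=-\delta\partial+(\delta+h\partial)\partial=0.\]
Since $\mathbb{F}$ is acyclic and $K_j$ is free, $\delta+h\partial$ factors as $dh$. This proves the claim.

Let $\iota_m$ and $\gamma_m$ be the operators attached to $\bg_m$. Put $\alpha_0=\pi$ and
\[\alpha_m=\pi\gamma_1\cdots\gamma_m\colon F_m\longrightarrow A,\qquad 1\leq m\leq n.\]
Each $\gamma_i$ anticommutes with $d$, so $\alpha_md=0$. We show by induction that
\begin{equation}\label{product}
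\alpha_mu=\pi\iota_1\cdots\iota_m\quad\mbox{on }K_m.
\end{equation}
The case $m=0$ is clear. For $m\geq 1$, equation (\ref{homotopy}) gives
\[\alpha_mu=\alpha_{m-1}u\iota_m+\alpha_{m-1}dh-\alpha_{m-1}h\partial .\]
The second summand is zero because $\alpha_{m-1}d=0$. The third is zero because $\partial(K_m)\subset IK_{m-1}$ and $IA=0$. The induction hypothesis applied to the first summand gives (\ref{product}).

For $|S|=n$, the element $\iota_1\cdots\iota_n(e_S)$ is the minor of $\BB$ on the rows $S$, times a sign $\epsilon$ that depends only on $n$. As $F_n$ is free, $\epsilon\alpha_n$ lifts to a map $\beta\colon F_n\to R$. By (\ref{product}),
\[\beta u(e_{T\setminus\{i_j\}})\equiv\Delta_j\pmod I .\]
Finally $u(e_T)\in F_{n+1}=0$, and therefore
\[0=du(e_T)=u\partial(e_T)=\sum_{j=0}^n(-1)^jf_{i_j}\,u(e_{T\setminus\{i_j\}}).\]
Applying $\beta$ shows that the elements $z_{i_j}=(-1)^j\beta u(e_{T\setminus\{i_j\}})$ form the required syzygy. \QED

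\begin{Corollary}\label{minors}
Consider a matrix whose columns are normal vectors.
\begin{enumerate}
\item[{\rm (i)}] Its $n\times n$ minors lie in $I_1(\varphi)$. If $c=1$, those on the first $n$ rows lie in $(J:a)+I$.
\item[{\rm (ii)}] Its $(n+1)\times(n+1)$ minors lie in $I$.
\end{enumerate}
\end{Corollary}

\demo Since $N>n$, any $n$ rows belong to some set $T$ as in the theorem. The first assertion follows because $I\subset I_1(\varphi)$. For the second, note that when $c=1$ the last coordinate of a syzygy lies in $J:a$.

For (ii), expand the minor along its last column $\bg$. Modulo $I$ the result is $\pm\,\zz\cdot\bg$ for a syzygy $\zz$, and this lies in $I$. \QED

\begin{Remark}\rm
The homological mechanism here is classical. Formula (\ref{product}) expresses the compatibility with products of the map
\[\Ext^m_R(A,A)\to\Hom_A\Big(\bigwedge\nolimits^m I/I^2,A\Big),\]
which for a regular sequence is Grothendieck's fundamental local isomorphism (\cite[Chapter I]{AK}). Part (i) of the corollary is in the spirit of Northcott's determinantal description of a link (\cite{No}). For normal vectors that span a free summand of $A^N$, part (ii) says that there are at most $n$ of them. That case follows from the argument of Vasconcelos (\cite{Va}) used in \cite{BE}. Our use of it depends on allowing arbitrary normal vectors.
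\end{Remark}

\subsubsection*{Fitting ideals}

We pass from minors to powers of $\m$ by two standard inclusions. Recall that if $M=R^b/P'$, then $\Fitt_0(M)$ is generated by the determinants of $b$ vectors of $P'$.

\begin{Lemma}\label{fitt}
Let $M$ be a module of finite length generated by $b$ elements. Then $\Fitt_0(M)$ contains both $\m^{\lambda(M)}$ and $\m^{b\cdot\LL(M)}$.
\end{Lemma}

\demo An extension $M$ of $M''$ by $M'$ has a block triangular presentation, so $\Fitt_0(M')\Fitt_0(M'')\subset\Fitt_0(M)$. Apply this along a composition series, using $\Fitt_0(R/\m)=\m$. For the second inclusion, take diagonal matrices with entries in $\m^{\LL(M)}$. \QED

\section{Almost Complete Intersections}

We now prove the conjecture for $c=1$, and then see what the argument gives when there are more generators.

\subsubsection*{Loewy lengths}

\begin{Theorem}\label{aci}
If $c=1$, then
\[\LL(R/I)\ \leq\ \LL(R/I_1(\varphi))+\LL(Q)\ \leq\ \lambda(Q).\]
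In particular $\m^{\lambda(Q)}\subset I$.
\end{Theorem}

\demo By Lemma~\ref{basic}(i), $\m^{\LL(Q)}I_1(\varphi)\subset I$. This gives the first inequality.

The images of the $n+1$ basis vectors generate $Q$. Hence one of them, say the $i$th, generates a submodule $Q'$ with $\LL(Q')=\LL(Q)$. In particular $\lambda(Q')\geq\LL(Q)$.

The quotient $M=Q/Q'$ is $R^n/P'$, where $P'$ consists of the normal vectors with their $i$th coordinate deleted. By Lemma~\ref{fitt} and Corollary~\ref{minors}(i),
\[\m^{\lambda(M)}\subset\Fitt_0(M)\subset I_1(\varphi).\]
Therefore $\LL(R/I_1(\varphi))\leq\lambda(M)\leq\lambda(Q)-\LL(Q)$. \QED

\subsubsection*{Regularity}

The following estimate is the familiar one for fat points.

\begin{Lemma}\label{fat}
A finite nonempty subscheme $Z\subset\PP^r$ satisfies $\reg Z\leq\sum_{p\in Z}\LL(\OO_{Z,p})$.
\end{Lemma}

\demo Write $L_p=\LL(\OO_{Z,p})$ and fix $p\in Z$. For each $p'\neq p$ in $Z$, choose a linear form $h_{p'}$ that vanishes at $p'$ and not at $p$. The product $H$ of the forms $h_{p'}^{L_{p'}}$ is zero on the other components of $Z$ and is a unit at $p$. The forms of degree $L_p-1$ span $\OO_{Z,p}$. Multiplying them by $H$ shows that the image of the forms of degree $\sum_{p'\in Z}L_{p'}-1$ contains the summand of $H^0(\OO_Z)$ supported at $p$. This holds for every $p$. \QED

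\begin{Theorem}\label{main}
Let $X$ and $\Lambda$ be as in Notation~\ref{notation}, in any characteristic and with no assumption of genericity. Suppose that $c=1$ or, more generally, that the ideal of $Z$ in $X$ is locally generated by $n+1$ elements. Then
\[\reg Z\ \leq\ \sum_{p\in Z}\LL(\OO_{Z,p})\ \leq\ q(X,\Lambda).\]
\end{Theorem}

\demo Fix $p\in Z$ and set $A=\OO_{Z,p}$. Let $Q'$ be the obstruction module of a list of $n+1$ generators of the ideal of $Z$ in $\OO_{X,p}$. By Lemma~\ref{basic}(ii) and Theorem~\ref{aci},
\[\lambda(Q_p)=\lambda(Q')+(c-1)\lambda(A)\geq c\cdot\LL(A).\]
Sum over $p$ and apply Lemma~\ref{fat}. \QED

\begin{Remark}\label{uses}\rm
We point out three consequences for $c=1$.
\begin{enumerate}
\item The inequality is sharp. If $Z$ lies on a line, then $\reg Z=\deg Z=q(X,\Lambda)$, by Lemma~\ref{basic} applied to ideals $(x^m,0)$ in one variable.
\item For every line $\Lambda_1\subset\Lambda$ one has $\deg(X\cap\Lambda_1)\leq\reg Z\leq q(X,\Lambda)$. Such a comparison is asked for in the discussion of secant lines in \cite{BE}.
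\item In characteristic zero, \cite[Theorem 1.1]{BE} gives $q(X,\Lambda)\leq n+1$ for the fibers of a general projection to $\PP^{n+1}$. Hence these fibers have regularity at most $n+1$, which is the case $c=1$ of \cite[Conjecture 1.3]{BE}. This deduction was the motivation for (\ref{conj}).
\end{enumerate}
\end{Remark}

\subsubsection*{More generators}

\begin{Theorem}\label{allc}
Let $c\geq1$ be arbitrary.
\begin{enumerate}
\item[{\rm (i)}] With $L=\LL(R/I)$, one has
\[\lambda(Q)\geq L+(c-1)\left\lceil\frac{L}{n+1}\right\rceil.\]
\item[{\rm (ii)}] If $Z=X\cap\Lambda$ has embedding dimension at most $e$ at every point, where $1\leq e\leq n$, then
\[\reg Z\leq\frac{c(e+1)}{e+c}\;q(X,\Lambda).\]
\end{enumerate}
\end{Theorem}

\demo (i) Set $M_0=Q$. Suppose that $M_i$, with $i<c-1$, is the quotient of $Q$ by the images of $i$ distinct basis vectors. Among the remaining basis vectors, choose one whose image generates a submodule of $M_i$ of Loewy length $\LL(M_i)$. Let $M_{i+1}$ be the quotient by this submodule, and put $M=M_{c-1}$. Each step lowers the length by at least $\LL(M_i)\geq\LL(M)$. Thus
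\[\lambda(Q)\geq\lambda(M)+(c-1)\LL(M).\]
The module $M$ is the quotient of $R^{n+1}$ by the normal vectors with $c-1$ coordinates deleted. So $\Fitt_0(M)\subset I$ by Corollary~\ref{minors}(ii). Lemma~\ref{fitt} now gives $\lambda(M)\geq L$ and $(n+1)\LL(M)\geq L$.

(ii) At a point $p\in Z$, some $n-e$ of the equations of $\Lambda$ are part of a regular system of parameters of $\OO_{X,p}$. Factoring them out presents $\OO_{Z,p}$ by $e+c$ equations in a smooth variety of dimension $e$. By Lemma~\ref{basic}(iii) this does not change $\lambda(Q_p)$. Part (i) then gives
\[\lambda(Q_p)\geq\frac{e+c}{e+1}\,\LL(\OO_{Z,p}),\]
and we conclude by Lemma~\ref{fat}. \QED

\section{Ideals of Quadrics}

From here on $k=\CC$. In this section $R=k[x_1,\ldots,x_e]_\m$ with $\m=(x_1,\ldots,x_e)$, the generators of $I$ are homogeneous, and $N=e+c$.

\subsubsection*{Content in the socle}

In \cite{HSV} an almost complete intersection is called $s$-balanced when $I_1(\varphi)=\m^s$. We need a condition of this kind for any number of generators, with $s$ equal to the socle degree.

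\begin{Proposition}\label{balanced}
Suppose that $R/I$ has socle degree $s$ and that $I_1(\varphi)\subset I+\m^s$. Then $\m Q=0$ and $\lambda(Q)\leq N$.
\end{Proposition}

\demo We have $\m I_1(\varphi)\subset I+\m^{s+1}=I$. Hence $\m Q=0$ by Lemma~\ref{basic}(i), and $Q$ is generated by $N$ elements. \QED

\begin{Example}\label{squares}\rm
Let $e=2s$, $J=(x_1^2,\ldots,x_e^2)$ and $a=(x_1+\cdots+x_e)^2$.
\begin{itemize}
\item By the hard Lefschetz theorem for $R/J$ (\cite{St}), multiplication by $a$ is injective on the components of degree at most $s-1$, and it maps degree $s-1$ onto degree $s+1$.
\item Hence $R/I$ has socle degree $s$ and length $\binom{2s+1}{s}$.
\item A syzygy with coefficients of degree less than $s$ has its last coordinate in $J$, so it is a combination of Koszul relations. Thus $I_1(\varphi)\subset I+\m^s$.
\item Proposition~\ref{balanced} and Theorem~\ref{aci} give $s+1\leq\lambda(Q)\leq 2s+1$.
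\end{itemize}
For random quadrics and $s\leq4$, the value $\lambda(Q)=2s+1$ was computed in \cite[Section 4]{BE}.
\end{Example}

\subsubsection*{Two families with many generators}

The bound $\lambda(Q)\leq N$ says that $\lambda(Q)/c\leq 1+e/c$. This is close to $1$ when $c$ is much larger than $e$.

\begin{Proposition}\label{family1}
Let $e\geq2$, $j\geq1$ and $t\geq0$. Let $I=(x_1^j,x_2,\ldots,x_e)^2$, generated by its $\binom{e+1}2$ minimal monomial generators together with $t$ zeros. Then
\[c=\binom e2+t,\qquad \LL(R/I)=2j,\qquad \lambda(Q)=j\left(\binom{e+1}2+t(e+1)\right).\]
\end{Proposition}

\demo The value of $c$ is immediate. The monomial $x_1^{2j-1}$ has the largest degree among those outside $I$, so $\LL(R/I)=2j$.

Suppose first that $j=1$ and $t=0$. The generators are minimal, so $I_1(\varphi)\subset\m$. Proposition~\ref{balanced} applies with $s=1$ and gives $\m R^N\subset P$. Conversely, let $g\colon\m^2\to R/\m^2$ be a homomorphism. Given $i$ and $h$, choose $l\neq h$. The equality
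\[x_l\,g(x_ix_h)=x_h\,g(x_ix_l)\]
shows that $g(x_ix_h)$ has no constant term. Thus $P=\m R^N$ and $\lambda(Q)=\binom{e+1}2$.

By Lemma~\ref{basic}(ii), each zero generator adds $\lambda(R/\m^2)=e+1$ to the length.

Finally, the substitution $x_1\mapsto x_1^j$ is a flat local map $R\to R$ whose closed fiber has length $j$. The formation of (\ref{defQ}) commutes with it, so it multiplies $\lambda(Q)$ by $j$. \QED

For the second family we use the theorem of Hochster and Laksov (\cite{HL}): for $N$ general forms of degree $d$ in $k[x_1,\ldots,x_e]$, the map that multiplies $N$-tuples of linear forms into degree $d+1$ has maximal rank.

\begin{Proposition}\label{family2}
Let $e\geq4$ be prime to $3$, and let $I$ be generated by $N=(e+1)(e+2)/6$ general quadrics. Then $I$ is $\m$-primary and
\[c=\frac{(e-1)(e-2)}6,\qquad\LL(R/I)=3,\qquad\lambda(Q)\leq N.\]
\end{Proposition}

\demo We have $Ne=\binom{e+2}3$, which is the dimension of the space of cubics. So the map of Hochster and Laksov is bijective. Its surjectivity gives $\m^3\subset I$. Its injectivity says that there are no nonzero syzygies with coefficients of degree at most one, that is, $I_1(\varphi)\subset\m^2$. Since $N<\binom{e+1}2$, the socle degree is $2$. Now apply Proposition~\ref{balanced}. \QED

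For $e=4$ these are the five quaternary quadrics with Hilbert function $(1,4,5)$ studied in \cite[Section 5]{HSV}.

\section{General Projections}

The conjecture concerns only fibers of general projections. We therefore have to show that the schemes above occur as entire fibers, with their given embeddings.

\subsubsection*{Prescribing a fiber}

We place a universal unfolding of the equations, in the manner of Mather's stable maps, on a complete intersection.

\begin{Theorem}\label{realize}
Let $I=(f_1,\ldots,f_N)\subset\CC[x_1,\ldots,x_e]$ be primary to $\m=(x_1,\ldots,x_e)$, with $N=e+c$ and $c\geq1$. Let $Z\subset\CC^e\subset\PP^e$ be the scheme it defines. Then there are an integer $n$ and a smooth complete intersection $X\subset\PP^{n+N}$ of dimension $n$ such that a general projection $X\to\PP^{n+c}$ has a fiber projectively equivalent to $Z$.
\end{Theorem}

\demo Choose $L$ such that $\m^L\subset I$ and $\deg f_i\leq L$ for all $i$. Since $\m^{L+1}\subset\m I$, Nakayama's lemma gives the following fact.
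\begin{quote}
$(*)$ Any $N$ polynomials that agree with $f_1,\ldots,f_N$ modulo $\m^{L+1}$ generate $I$ locally at the origin.
\end{quote}

Let $V$ be the space of $N$-tuples of polynomials in $x=(x_1,\ldots,x_e)$ of degree at most $L$, so that $f=(f_1,\ldots,f_N)\in V$. Let $\PP^r$ be the projective closure of $\CC^e\times V$. We write $(x,v)$ for the affine coordinates and $o$ for the origin. Set $n=r-N$. For an $N$-tuple $G$ of forms of degree $L+2$ in $(x,v)$, put
\[F(x,v)=f(x)+v(x)+G(x,v).\]
The first two summands have degree at most $L+1$ in $(x,v)$. Let $X\subset\PP^r$ be defined by the homogenization $F^h$ of $F$ in degree $L+2$.

Let $\Lambda_v$ be the closure of $\CC^e\times\{v\}$. All the $\Lambda_v$ have the same hyperplane at infinity $\Sigma\simeq\PP^{e-1}$. Projection from $\Sigma$ has target $\PP^{r-e}=\PP^{n+c}$. We regard $Z$ as a subscheme of $\Lambda_0$.

\medskip

{\em The choice of $G$.} For each point $p\neq o$ of $\PP^r$, the map $G\mapsto F^h(p)$ is an affine surjection onto $\CC^N$. So the pairs $(p,G)$ with $F^h(p)=0$ form an affine bundle over $\PP^r\setminus\{o\}$. By generic smoothness, for general $G$ the scheme $X$ is smooth of codimension $N$ away from $o$.

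At $o$, the linear part of $F_i$ is the coordinate $v_i(0)$ plus a linear form in $x$. These linear parts are independent, so $X$ is smooth of codimension $N$ at $o$ as well. Being a smooth complete intersection of positive dimension, $X$ is irreducible.

Since $\dim\Lambda_0=e<N$, a dimension count in the same bundle shows that for general $G$ the intersection $X\cap\Lambda_0$ is supported at $o$. By $(*)$ it equals $Z$. We fix such a $G$.

\medskip

{\em Moving the center.} For $\sigma\in\GL_{r+1}(\CC)$, let $F^\sigma$ be the dehomogenization of $F^h\circ\sigma$, which defines $\sigma^{-1}X$. Let $\Theta(\sigma,v)\in V$ be the Taylor polynomial of order $L$, at $x=0$, of the map $x\mapsto F^\sigma(x,v)$.

A monomial of $G$ of degree at most $L$ in $x$ has degree at least two in $v$. Therefore
\[\Theta(1,v)=f+v+\mbox{terms of order at least two in }v.\]
By the implicit function theorem, for $\sigma$ in a Euclidean neighborhood of $1$ there is $v(\sigma)\in V$, depending continuously on $\sigma$, with
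\[v(1)=0,\qquad \Theta(\sigma,v(\sigma))=f.\]
By $(*)$, the component of $\sigma^{-1}X\cap\Lambda_{v(\sigma)}$ at $(0,v(\sigma))$ is the translate of $Z$ by $v(\sigma)$.

The schemes $\sigma^{-1}X\cap\Lambda_v$ form a proper family over the pairs $(\sigma,v)$, and its member at $(1,0)$ is $Z$. By semicontinuity the nearby members are finite of degree at most $\deg Z$. Hence, for $\sigma$ close to $1$, the translate of $Z$ is the whole intersection.

\medskip

{\em Conclusion.} Let $\Gamma$ be the set of $\sigma\in\GL_{r+1}(\CC)$ such that $\sigma^{-1}X\cap\Lambda_0=Z$ as schemes. It is constructible: containing $Z$ is a closed condition, and being finite of degree at most $\deg Z$ is an open one. For $\sigma\in\Gamma$, the center $\sigma\Sigma$ misses $X$, and $\sigma Z$ is a fiber of the projection from it.

Translation by $v(\sigma)$ fixes $\Sigma$ and carries $\Lambda_0$ to $\Lambda_{v(\sigma)}$. So the previous step shows that the constructible set $\{\sigma\Sigma\mid\sigma\in\Gamma\}$ contains a Euclidean neighborhood of $\Sigma$ in the Grassmannian. It therefore contains a dense Zariski open set. \QED

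\subsubsection*{Failure of the inequality}

\begin{Theorem}\label{false}
In each of the following cases there is a smooth complex complete intersection $X$, of some dimension $n$, whose general projection to $\PP^{n+c}$ has a fiber $Z=X\cap\Lambda$ with the stated invariants.
\begin{enumerate}
\item[{\rm (i)}] For $c=\binom e2+t$, with $e\geq4$ and $0\leq t\leq(e-3)/2$, and for any $j\geq1$,
\[q(X,\Lambda)=j\cdot\frac{\binom{e+1}2+t(e+1)}{\binom e2+t}\ <\ 2j=\reg Z.\]
\item[{\rm (ii)}] For $c=(e-1)(e-2)/6$, with $e\geq7$ prime to $3$,
\[q(X,\Lambda)\leq\frac{(e+1)(e+2)}{(e-1)(e-2)}\ <\ 3=\reg Z.\]
\end{enumerate}
Thus {\rm (\ref{conj})} fails for $c=5,6,7$, and for a set of values of $c$ of lower density at least $1/2$. For the values in {\rm (i)} it cannot be repaired by adding a constant. No inequality $\reg Z\leq\kappa\,q(X,\Lambda)$ with $\kappa<3$ holds for all $c$.
\end{Theorem}

\demo Apply Theorem~\ref{realize} to the ideals of Propositions~\ref{family1} and~\ref{family2}. By Lemma~\ref{basic}(iii), $q(X,\Lambda)=\lambda(Q)/c$, where $Q$ is the module of those propositions.

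Both ideals are homogeneous. The forms of degree $m$ on $\PP^r$ restrict to the polynomials of degree at most $m$ in $x_1,\ldots,x_e$. These span $R/I$ exactly when $m$ is at least the socle degree. Hence $\reg Z=\LL(R/I)$.

The strict inequality in (i) is equivalent to $2t(e-1)<e(e-3)$, which holds in the given range. In (ii) the fraction equals $12/5$ at $e=7$ and decreases to $1$ as $e$ grows.

The value $c=6$ comes from (i) with $e=4$, and $c=5,7$ come from (ii) with $e=7,8$. Of the $e$ integers in the interval $\left[\binom e2,\binom{e+1}2\right)$, case (i) covers $\lfloor(e-1)/2\rfloor$, which gives the density. The last two assertions follow by letting $j$ grow in (i) and $e$ grow in (ii). \QED

\begin{Example}\rm
The simplest case is $e=4$, $j=1$, $t=0$, where one may take $L=2$ in the proof of Theorem~\ref{realize}.
\begin{itemize}
\item $I=(x_1,x_2,x_3,x_4)^2$ has $N=10$ generators, so $c=6$.
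\item $\lambda(R/I)=5$ and $\lambda(\Hom_R(I,R/I))=40$, so $\lambda(Q)=10$.
\item $X\subset\PP^{154}$ is a smooth intersection of ten quartics, of dimension $144$.
\item A general projection $X\to\PP^{150}$ has a fiber with $\reg Z=2$ and $q(X,\Lambda)=5/3$.
\end{itemize}
The same ideal in three variables, with $c=3$, is treated in \cite[Section 4]{BE}. There (\ref{conj}) is an equality.
\end{Example}

\begin{Remark}\rm
In case (i) the $x_1$-axis meets $X$ in a scheme of degree $2j>q(X,\Lambda)$. So the comparison with secant lines in Remark~\ref{uses} also fails for these values of $c$. On the other hand, $n$ is large in all our examples, and they do not contradict the bound $\reg Z\leq n/c+1$ of \cite[Conjecture 1.3]{BE}.
\end{Remark}

\begin{Remark}\rm
We have not decided (\ref{conj}) for $c=2,3,4$, nor for the larger values missed by Theorem~\ref{false}.

There is a candidate counterexample for $c=3$. In the series $(1-t^2)^{19}/(1-t)^{16}$, the coefficient of $t^7$ is zero and the earlier ones are positive. Fr\"oberg's conjecture (\cite{Fr}) therefore suggests that $19$ general quadrics in $16$ variables satisfy Proposition~\ref{balanced} with $s=6$. This would give a fiber with $\reg Z=7$ and $q(X,\Lambda)\leq19/3$. We have not verified the required Hilbert function.
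\end{Remark}

\end{document}
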